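# Maximal KAM tori with polynomial decay for the NLS on the circle, without external parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nonlinear Schrödinger equation on the circle has maximal invariant tori whose Fourier amplitudes decay like $|j|^{-p}$, for every sufficiently large $p$. The equation is fixed: the nonlinearity $f(|u|^2)u$ is any nonzero analytic one, and the convolution potential is any potential whose multiplier has sup norm less than $1/2$, for instance zero. The tori exist for most actions and carry nonresonant linear flows.

## 1. Introduction

Consider
$$iu_t+u_{xx}-V*u+f(|u|^2)u=0,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z.\tag{NLS}$$
Here $u=\sum u_je^{ijx}$ and $(V*u)_j=V_ju_j$, with $(V_j)$ real and bounded. The function $f$ is real analytic near $0$, with $f(0)=0$. Put $\lambda_j=j^2+V_j$, $\|V\|_\infty=\sup|V_j|$ and $\langle j\rangle=\max(1,|j|)$.

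An invariant torus is *maximal* if it has one angle for each Fourier mode and its points satisfy $\frac12\sqrt{I_j}\le|u_j|\le2\sqrt{I_j}$ for all $j$, for some actions $I_j>0$.

### Previous results

*With $V$ as an external parameter.* Bourgain [B] constructed maximal tori with Gevrey decay for the quintic equation; see also [CLSY]. Biasco, Massetti and Procesi [BMP1] proved that for each Diophantine frequency and each sequence of actions in a small Gevrey ball, *some* $V$ yields an invariant torus. Most potentials and most Gevrey data are treated in [BCGP].

The slowest decay known for maximal tori is $\exp(-c\log^\sigma|j|)$ with $\sigma>2$, due to Cong [C] and extended in [W]. Finite regularity was reached in [BMP2], but only for tori built on a sparse set of modes.

*For a fixed equation* ($V=0$, $f'(0)\ne0$). Kuksin and Pöschel [KP] constructed finite-dimensional tori. Bernier, Grébert and Robert [BGR] constructed infinite-dimensional tori on sparse sets of modes. Bernier and Procesi [BP] removed the sparsity. Their actions decay super-exponentially, and they point out that their tori need not be maximal.

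*Polynomial decay.* Kuksin [K, Problem 7.1] asked whether full-dimensional tori with polynomially decaying actions persist. To my knowledge, no positive result was known for a nonintegrable NLS, even with external parameters. Tong and Li [TL] proved local nonpersistence for the quintic equation with a specially constructed Diophantine multiplier, of size about $1$, which creates near-resonant four-wave interactions.

### The result

**Theorem.** *Let $\nu=10^{-6}$. There is an absolute constant $p_0$ with the following property. Let $p\ge p_0$, $\|V\|_\infty<1/2$, $f\not\equiv0$ and $0<\varepsilon\le\varepsilon_*(f,V,p)$.*

- **(A)** *If $f'(0)\ne0$, let $a_j=\varepsilon\langle j\rangle^{-p}$ and $\eta\in[0,1/2]$.*
- **(B)** *If $f'(0)=0$, let $a_0=r$, $a_j=r\varepsilon|j|^{-p}$ for $j\ne0$, and $\eta=1/2$, where $0<r\le r_*(f,V,p,\varepsilon)$.*

*Give $\mathcal I=\prod_{j\in\mathbb Z}[\eta a_j^2,a_j^2]$ the product of the uniform probability measures. For all $I$ in a Borel subset of $\mathcal I$ of measure at least $1-\varepsilon^\nu$, there are $\omega\in\mathbb R^{\mathbb Z}$ and $U:\mathbb T^{\mathbb Z}\to\mathbb C^{\mathbb Z}$ such that:*

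1. *For every $\theta$, the function $u(t,x)=\sum_jU_j(\theta-\omega t)e^{ijx}$ is a global classical solution of (NLS).*
2. *$|U_j(\theta)-\sqrt{I_j}e^{i\theta_j}|\le\varepsilon^\nu a_j$ for all $j$, and $U$ extends holomorphically, with the same bound, to $\sup_j|\operatorname{Im}\theta_j|<1/4$. Moreover $U$ is continuous from the product topology to $H^m$ for every $m<p-\frac12$, so the solutions are almost periodic in $H^m$.*
3. *$|\omega_j-\lambda_j|\le\varepsilon^\nu$, and the $\omega_j$ are rationally independent.*
4. *If $\eta=1/2$, then $U$ is injective and its image is a maximal torus. Every orbit on it is dense, and none of its points belongs to $H^{p-1/2}$.*

Compared with the main theorem of [BMP1], the Gevrey weight is removed, and the potential is prescribed instead of being adjusted to the torus. The theorem answers Kuksin's question affirmatively for (NLS) and large exponents. It also gives the first maximal tori, at any decay rate, for nonintegrable equations (NLS) without external parameters. Case (B) includes Bourgain's quintic equation with $V=0$.

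The constant $p_0$ is very large and is not optimised. Unlike [BMP1], we do not treat $x$-dependent $f$, prescribe the frequencies, or prove linear stability.

### Method

We impose no Diophantine condition. We measure the Fourier coefficients of the perturbation in $\ell^s$ with $s=1/100$, which is still a convolution algebra. The actions are revealed with increasing precision. If each Fourier mode is resonant with conditional probability at most $\vartheta$, then the resonant part of the perturbation typically has relative size about $\vartheta^{1/s}$. It can therefore be left in the remainder, and no spatial decay is spent on small divisors.

Several ingredients come from earlier work:

- separating the actions from the Cartesian monomials [B, BMP1];
- the quartic twist [KP];
- action-dependent divisors on shrinking domains [A];
- adding modes successively [P, BGR, BP];
- the action-Töplitz structure of [BP], of which our norms (2.2) are an $\ell^2$ variant.

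Fractional moments are classical in localisation theory [AM], and are used for a single normal form step in [TL]. The proof below uses no result from these papers.

## 2. Hamiltonians and norms

**Normalisation.** Let $F'=-f$ and $F(0)=0$, so that $F(y)=F_qy^q+\cdots$ with $F_q\neq0$ and $q\ge2$. In case (A) we have $q=2$, and we put $K=1$. In case (B) we put $K=r^{2-2q}$, divide $u$ and the $a_j$ by $r$, divide time by $K$, and replace $F$ by $r^{-2q}F(r^2\,\cdot)$.

In both cases (NLS) becomes $i\dot u_j=\partial H/\partial\bar u_j$, where
$$H=K\sum_j\lambda_j|u_j|^2+\int_{\mathbb T}F(|u|^2)\frac{dx}{2\pi}.$$
Now $a_j=\varepsilon|j|^{-p}$ for $j\ne0$, and $a_0$ is $\varepsilon$ or $1$. We may assume $K\ge1$ and $a_0^2\le K\varepsilon^2$.

**Conventions.** Fix $s=1/100$. Constants $C$ may depend on $f,V,p$ only. Each step has a small parameter $\tau$, and we put $L=\tau^{-\gamma}$. We always assume that $\varepsilon$ and $\tau$ are small in terms of $f,V,p,\gamma$.

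We write $X\prec Y$ if $X\le L^DY$ with an absolute exponent $D$, independent of $\gamma,p,f,V$. In particular $C\prec1$. Only finitely many exponents $D$ occur. We fix the absolute constant $\gamma>0$ so small that $L^D\le\tau^{-0.001}$ for all of them.

**Phase space.** We treat $u_j$ and $v_j=\bar u_j$ as independent variables and put $w_j=u_jv_j$. A *label* is a symbol $j^\pm$. We set $z_{j^+}=u_j$, $z_{j^-}=v_j$ and $\overline{j^\pm}=j^\mp$. Let $W$ be the Banach space with norm $|z|_W=\sup|z_{j^\pm}|/a_j$. Put
$$X_G=(-i\partial_vG,\,i\partial_uG),\qquad \operatorname{ad}_SG=\{G,S\}=dG(X_S).$$

The *charge* $\kappa$ of a monomial is defined by $\kappa_j=\deg_{u_j}-\deg_{v_j}$, and $|\kappa|=\sum|\kappa_j|$. All our monomials are *conserving*, meaning $\sum\kappa_j=\sum j\kappa_j=0$. If $h$ is a function of the actions, then $\{h,\cdot\}$ multiplies a term of charge $\kappa$ by $i\kappa\cdot\nabla h$.

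**Frames.** A *frame* is $\mathfrak f=(M,c,\rho,\sigma)$, with $M\ge0$ an integer, $0<\rho\le1$ and $2\le\sigma\le3$. Modes with $|j|<M$ are *near* and the others are *far*. The centre $c$ has a component $c_j\in[0,a_j^2]$ for each near $j$.

Let $\mathcal A$ be the algebra of bounded holomorphic functions of the near actions on the polydisc $|w_j-c_j|<\rho$, with the sup norm $|\cdot|$. For near $j$ put $b_j=e^\sigma(a_j^2+\rho)^{1/2}$. Then $b_j\ge4a_j$, $b_j\ge\sqrt\rho$, and $|w_j|\le b_j^2$ on the polydisc.

A *series* is an expression
$$G=\sum_{\ell,k}u^{[\ell]}\frac1{k!}\sum_{\alpha_1,\dots,\alpha_k\ \rm far}g_{\ell,k}(\alpha)\,z_{\alpha_1}\cdots z_{\alpha_k},\qquad u^{[\ell]}=\prod_{j\ \rm near}u_j^{\ell_j^+}v_j^{\ell_j^-}.\tag{2.1}$$
Here $\ell$ is an integer vector indexed by the near modes, and $\ell_j^\pm=\max(\pm\ell_j,0)$. Each $g_{\ell,k}$ is a symmetric $\mathcal A$-valued array supported on conserving monomials. The term $(\ell,k)$ is a *block*, and $k$ is its *far degree*. A series is *real* if its coefficients have the conjugation symmetry that makes it real for $v=\bar u$.

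For sequences and matrices with entries in $\mathcal A$ or $\mathbb R$, define
$$\begin{aligned}|g|_{(1)}&=\inf\{|y_*|+\|y\|_{\ell^2}:\ g_j=y_*+y_j\},\\ |g|_{(2)}&=\inf\{|y_*|+\|y\|_{\ell^2}+\|y'\|_{\ell^2}+\|y''\|_{\ell^2}:\ g_{ij}=y_*+y_i+y'_j+y''_{ij}\text{ for }i\ne j\}.\end{aligned}\tag{2.2}$$
A matrix supported on one row or column has $(2)$-norm at most the $(1)$-norm of that row or column.

For an array $g$ put
$$[g]=\max\Big\{\sup_\alpha|g(\alpha)|,\ \sup_\beta\big|(g(j^+,j^-,\beta))_j\big|_{(1)},\ \sup_\beta\big|(g(i^+,i^-,j^+,j^-,\beta))_{i,j}\big|_{(2)}\Big\}.$$
Here $\beta$ fills the remaining slots, and terms that need more than $k$ slots are omitted. Clearly $[g]\le\|g\|_{\ell^2}$. The *size* of a block and the norm of a series are
$$|G|_{\ell,k}=\frac{\rho^{k/2}}{k!}[g_{\ell,k}]\prod_jb_j^{|\ell_j|},\qquad\|G\|=\Big(\sum_{\ell,k}|G|_{\ell,k}^s\Big)^{1/s}.$$
This is a complete quasi-norm. It satisfies $\|G+G'\|^s\le\|G\|^s+\|G'\|^s$ and $\sum|G|_{\ell,k}\le\|G\|$. Replacing $[g]$ by $\|g\|_{\ell^2}$ defines $\|G\|^{HS}$.

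We use three elementary facts.

- **(F1)** In a conserving monomial, any one label is determined by the others.
- **(F2)** Keeping only the monomials whose charge and far degree lie in a given set does not increase any block size. Indeed, the charge of $(j^+,j^-,\beta)$ does not depend on $j$.
- **(F3)** A bounded linear map on coefficients acts on $[\cdot]$ and $\|\cdot\|_{\ell^2}$ with at most the same norm.

## 3. Vector fields and brackets

**Lemma 1.** *Suppose $\sum_{j\ \rm far}a_j\le\sqrt\rho/8$. On the set where $|z|_W<2$ and $|w_j-c_j|<\rho/2$ for all near $j$, a series of finite norm converges absolutely, and*
$$|G|\le\|G\|,\qquad|\{w_j,G\}|\le\|G\|,\qquad|X_G|_W\le C\|G\|/\rho.$$

*Proof.* On this set $|z_{j^\pm}|\le b_j/2$ for near $j$, and $\sum_{\alpha\ \rm far}|z_\alpha|\le\sqrt\rho/2$. So a block with $n=|\ell|+k$ factors is bounded by $2^{-n}|G|_{\ell,k}$. Since $|\kappa_j|\le n$, the first two bounds follow.

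Now differentiate a block with respect to $z_{j^\pm}$. If the derivative falls on a coefficient, Cauchy's estimate gives the bound $4a_j|G|_{\ell,k}/\rho$.

Otherwise the derivative removes one of the $n$ factors. By conservation, another factor has a mode $j'$ with $|j'|\ge|j|/n$, and this factor is at most $2n^pa_j$. There are at most $n^2$ choices for the two positions. By (F1), no summation over the second label is needed. The two omitted weights are each at least $\sqrt\rho$, so we obtain $2n^{p+2}2^{2-n}a_j|G|_{\ell,k}/\rho$. Summing over the blocks finishes the proof. ∎

In particular $X_G$, being bounded with holomorphic components, is holomorphic with values in $W$.

Fix a frame with $M\le L$ and $\sigma\le3-3/L$. For $1\le t\le4$, let $\|\cdot\|_t$ be the norm in the frame $(M,c,t\rho,\sigma+(t-1)/L)$. It increases with $t$.

A block is *short* if $k\le3$ and $|\ell|\le L^2$. Put $\mathfrak m=\sum_{j\ \rm far}w_j$. A *generator* is a series $S=S^0+\mathfrak mS^1$, where $S^0$ and $S^1$ consist of short blocks and
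$$|S|_{\rm g}:=\|S^0\|_4^{HS}+\rho\|S^1\|_4^{HS}<\infty.$$

**Lemma 2.** *We have $\|S\|_4\le C|S|_{\rm g}$. For $1\le t<t'\le3$,*
$$\|\{G,S\}\|_t\prec\frac{|S|_{\rm g}}{(t'-t)\rho}\|G\|_{t'}.\tag{3.1}$$
*If $|S|_{\rm g}\le\tau^{0.04}\rho$, then*
$$\Big\|\sum_{n\ge1}\frac{\operatorname{ad}_S^nG}{(n+1)!}\Big\|_1\prec\frac{|S|_{\rm g}}\rho\|G\|_2.\tag{3.2}$$

*Proof. Far variables.* Let $g$ be an array of $G$, and $g'$ an array of $S^0$ or $S^1$. The product and the bracket of the corresponding far polynomials have the arrays
$$\sum_Jg(\alpha_J)g'(\alpha_{J^c})\qquad\text{and}\qquad\sum_J\sum_\beta\pm i\,g(\alpha_J,\beta)g'(\alpha_{J^c},\bar\beta).$$
Here $J$ runs over the sets of slots of the appropriate cardinality. By (F1), at most one $\beta$ contributes, and it is a function of $\alpha_{J^c}$.

We claim that each $J$-summand has $[\cdot]\le2[g]\|g'\|_{\ell^2}$. The sup bound is clear. Call one of the pairs $(i^+,i^-)$, $(j^+,j^-)$ in the definition of $[\cdot]$ *touched* if it has a slot in $J^c$. The factor $g'$ is square summable in the touched indices and independent of the untouched ones.

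- If no pair is touched, use the corresponding norm of $g$.
- If all pairs are touched, use $\sup|g|$ to get an $\ell^2$ bound.
- If $i$ is touched and $j$ is not, decompose $g$ in the $(1)$-norm for each fixed $i$. The summand becomes $g'_i(y_{*,i}+y_{ij})$, which is an $\ell^2$ sequence in $i$ plus an $\ell^2$ matrix.

This proves the claim.

The number of sets $J$ is the binomial coefficient that matches the factorials in the block sizes. Also $u^{[\ell]}u^{[\ell']}=u^{[\ell+\ell']}\prod w_j^{n_j}$ with $2n_j=|\ell_j|+|\ell'_j|-|\ell_j+\ell'_j|$, and $|w_j|\le b_j^2$. Hence the product of two blocks has size at most $2|G|_{\ell,k}|S^\iota|^{HS}_{\ell',k'}$, for $\iota=0,1$. Their far bracket satisfies the same bound multiplied by $kk'/\rho$.

*Near variables.* The contribution of a near mode $j$ to the bracket is
$$-iu^{[\ell]}u^{[\ell']}\Big(\ell_j\,g\,\partial_{w_j}g'-\ell'_j\,g'\partial_{w_j}g+\big(\ell_j^+\ell_j'^-{}-\ell_j^-\ell_j'^+\big)\frac{gg'}{w_j}\Big).$$
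If the last term is nonzero, then $n_j\ge1$. The division by $w_j$ then creates no singularity and costs $b_j^{-2}\le1/\rho$.

In every term, near or far, $G$ undergoes just one of three operations: multiplication by at most $|\ell|$, multiplication by $k$, or $\rho\,\partial_{w_j}$. Each costs at most $CL/(t'-t)$ in passing from $t'$ to $t$. On $S^\iota$ these operations cost at most $CL^2$. There are at most $2L$ near modes. Summing $s$-th powers over pairs of blocks proves the bracket estimate for $S^0$ and $S^1$ in terms of their $HS$ norms.

*The factor $\mathfrak m$.* We have $\{G,\mathfrak mS^1\}=\mathfrak m\{G,S^1\}+S^1\{G,\mathfrak m\}$, and $\{\cdot,\mathfrak m\}$ multiplies a block by $i\sum\ell_j$. So it suffices to show that $\|\mathfrak mG\|_t\le C\rho\|G\|_t$.

The array of $\mathfrak m$ is $\mathbf 1_{\alpha_2=\bar\alpha_1}$. In a $J$-summand there are four possibilities for its two slots.

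- They touch no pair. Then the factor is a constant, $0$ or $1$.
- They form one pair. Then the summand is independent of that index.
- Exactly one belongs to a pair. Then the summand is supported on one value of that index.
- They belong to different pairs. Then the summand vanishes for $i\ne j$.

In each case the summand has $[\cdot]\le[g]$. This proves (3.1) and the bound on $\|S\|_4$.

Finally, apply (3.1) $n$ times with increments $1/n$. This gives $\|\operatorname{ad}_S^nG\|_1/n!\le(eL^D|S|_{\rm g}/\rho)^n\|G\|_2$, and (3.2) follows by summing $s$-th powers. ∎

## 4. Twist and divisors

Let $A^0$ be the symmetric matrix with entries
$$A^0_{ij}=\mu(2-\delta_{ij}),\qquad A^0_{0j}=\frac{2\mu}{q-1},\qquad A^0_{00}=\frac{2\mu}{q(q-1)}\qquad(i,j\ne0).$$
The number $\mu$ is specified in Section 6, and $|\mu|$ is bounded above and below in terms of $f$. For $q=2$, all entries equal $\mu(2-\delta_{ij})$.

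Our integrable Hamiltonians are the real quadratic polynomials
$$h=\text{const}+K\sum_j(\lambda_j+\zeta_j)w_j+\tfrac12\sum_{i,j}A_{ij}w_iw_j,\qquad A=A^0+B,\tag{4.1}$$
with $B$ symmetric. Put
$$\Delta(h)=\sup|\zeta_j|+\sup|B_{jj}|+|B|_{(2)},\qquad d_\kappa(I)=\kappa\cdot\nabla h(I).$$
The divisor $d_\kappa$ is affine in $I$, with gradient $A\kappa$.

We assume $\Delta(h)\le\Delta_0$, where $\Delta_0=\Delta_0(f,V)$ is small. Since $\sum a_j^2\le CK\varepsilon^2$, we then have
$$|K^{-1}\partial_jh(I)-\lambda_j|\le\Delta(h)+C\varepsilon^2\le\tfrac14(1-2\|V\|_\infty)\qquad\text{for }I\in\textstyle\prod[0,a_j^2].\tag{4.2}$$

**Lemma 3.** *There are $c_1>0$ and $C_1$, depending only on $f$, with the following property. Let $\kappa$ be a finitely supported integer vector, and let $J\ni0$ be a finite set with $\kappa|_J\neq0$. Then $\|A\kappa\|_{\ell^2(J)}\ge c_1$ in each of these cases:*

*(a) $\sum\kappa_j=0$ and $\sum_{j\notin J}|\kappa_j|\le4$;*

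*(b) $\operatorname{supp}\kappa\subset J$ and $|J|\ge C_1$.*

*Proof.* Put $J'=J\setminus\{0\}$, $\Sigma=\sum_{j\ne0}\kappa_j$ and $\Theta=\|\kappa\|_{\ell^2}+|\Sigma|\ge1$. By (2.2), $B\kappa$ is a constant sequence plus an $\ell^2$ sequence, each of size $O(\Delta_0\Theta)$. Hence
$$(A\kappa)_0=\frac{2\mu}{q-1}\Big(\Sigma+\frac{\kappa_0}q\Big)+O(\Delta_0\Theta),\qquad(A\kappa)_j=\xi_*-\mu\kappa_j+\xi_j\quad(j\ne0),$$
where $\xi_*=2\mu\big(\Sigma+\frac{\kappa_0}{q-1}\big)+O(\Delta_0\Theta)$ and $\|\xi\|_{\ell^2}=O(\Delta_0\Theta)$.

Let $\Gamma=\|A\kappa\|_{\ell^2(J)}+\Delta_0\Theta$. As $\Delta_0$ is small, it suffices to prove $\Theta\le C\Gamma$. If $J'\neq\emptyset$, projecting orthogonally to the constants in $\ell^2(J')$ gives
$$\|\kappa\|_{\ell^2(J')}\le C\Gamma+|J'|^{-1/2}\Big|\sum_{j\in J'}\kappa_j\Big|.\tag{4.3}$$

(a) Here $\Sigma=-\kappa_0$. The formula for $(A\kappa)_0$ gives $|\kappa_0|\le C\Gamma$, and so $|\xi_*|\le C\Gamma$. If $|J'|\le64$, the formula for $(A\kappa)_j$ gives $\|\kappa\|_{\ell^2(J)}\le C\Gamma$. If $|J'|>64$, then (4.3) gives $\|\kappa\|_{\ell^2(J)}\le C\Gamma+\frac12$. We conclude because $\|\kappa\|_{\ell^2(J)}\ge1$ and $\Theta\le6\|\kappa\|_{\ell^2(J)}$.

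(b) We have $|\xi_*|\le(\Gamma+C\Theta)|J'|^{-1/2}$. The linear forms $\Sigma+\kappa_0/q$ and $\Sigma+\kappa_0/(q-1)$ are independent, so $|\kappa_0|+|\Sigma|\le C\Gamma+C\Theta|J'|^{-1/2}$. By (4.3), $\Theta$ satisfies a bound of the same form. Now take $C_1$ large. ∎

A tuple $\alpha$ of far labels is *paired* if it contains both $j^+$ and $j^-$ for some $j$. Put $\Omega(\alpha)=\sum\pm j^2$, summed over the labels $j^\pm$ of $\alpha$.

**Lemma 4.** *Let $M\le L$ and $I\in\prod[0,a_j^2]$.*

*(i) If $\kappa$ is conserving and $0<|\kappa|\le4$, then $|\kappa\cdot\lambda|$ and $|d_\kappa(I)|$ are at least $1-2\|V\|_\infty$.*

*(ii) In a short block, all conserving paired tuples give the same charge. The conserving unpaired tuples satisfy $\sum_\alpha\langle\Omega(\alpha)\rangle^{-2}\prec1$.*

*(iii) In a short block, $|d_\kappa(I)|\ge|\Omega(\alpha)|-2L^4$.*

*Proof.* (i) We must have $\kappa=\mathbf e_{j_1}+\mathbf e_{j_2}-\mathbf e_{j_3}-\mathbf e_{j_4}$, with $\sum\kappa_jj^2=2(j_1-j_3)(j_1-j_4)\ne0$. So $|\kappa\cdot\lambda|\ge2-4\|V\|_\infty$, and (4.2) applies.

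(ii) The first assertion follows from (F1), since $k\le3$. For the second, fix the signs of the labels. The far momentum is fixed, and up to sign we call it $m$; then $|m|\le L^3$. The case $k\le1$ is trivial. The other cases are as follows.

- If all signs agree, then $|\Omega|\ge j_1^2+\dots+j_{k-1}^2$, and $j_k$ is determined.
- If $k=2$ and the signs differ, then $j_1-j_2=m\ne0$ and $|\Omega|\ge|2j_1-m|$.
- If $k=3$ and the signs are mixed, write $j_1+j_2-j_3=m$. Then $|\Omega|=|m^2-2XY|$ with $X=j_1-m$ and $Y=j_2-m$. Both are nonzero because the tuple is unpaired. Also $\langle\Omega\rangle\ge|XY|/\langle m\rangle^2$.

The sum is therefore at most $C\langle m\rangle^4$.

(iii) This follows from (4.2), $K\ge1$ and $|\sum\ell_jj^2|\le L^4$. ∎

## 5. The iterative step

Given a series $G$, let $P_k$ be its part of far degree $k$, for $k\le3$. Let $P_4$ be its *zero-charge* part of far degree $4$. Put $P=P_0+\dots+P_4$ and $Q=G-P$.

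A *state* with parameters $(\mathfrak f,\tau,\Lambda)$ is a Hamiltonian $h+G$, where $h$ has the form (4.1) and $G$ is a real series in the frame $\mathfrak f$ with
$$\|P_k\|\le\pi_k:=\rho^2\tau^{20-2k}\quad(0\le k\le4),\qquad\|Q\|\le\Lambda\rho^2.$$
We also define the domains
$$\mathcal D(\mathfrak f,R)=\{z:\ |z|_W<R,\ |w_j-c_j|<\rho/4\text{ for near }j\}.$$

**Proposition 5.** *Let $h+G$ be a state with $\Delta(h)\le\Delta_0$ and $1\le\Lambda\le L$. Let $M\le M'\le L$, $\rho'=\tau\rho$ and $\sigma'=\sigma-3/L\ge2$. Assume*
$$\sum_{|j|\ge M}a_j\le\sqrt{\rho'}/8.\tag{5.1}$$
*Let $\mathcal C$ be a product of intervals $\mathcal C_j\subset[0,a_j^2]$ with $\min(\rho/16,a_j^2/2)\le|\mathcal C_j|\le\rho/8$, and with $c_j\in\mathcal C_j$ for near $j$. Choose one of the following:*

- *an **enlarging step**, with $\tau'=\tau^{1/500}$;*
- *an **ordinary step**, with $M'=M$ and $\tau'=\tau^{1.01}$.*

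*Then for all $I^\circ\in\mathcal C$ outside a set of relative measure at most $\tau^{0.01}$, the following holds. Put $c'=(I_j^\circ)_{|j|<M'}$ and $\mathfrak f'=(M',c',\rho',\sigma')$. There are a state $h'+G'$ with parameters $(\mathfrak f',\tau',2^{1/s}\Lambda)$ and a real generator $S$, with flow $\Phi^t$, such that:*

*(a) for $R\le2$ and complex $|t|\le\tau^{-0.02}$, $\Phi^t$ maps $\mathcal D(\mathfrak f',R-\tau^{0.02})$ into $\mathcal D(\mathfrak f,R)$;*

*(b) $(h+G)\circ\Phi^1=h'+G'$ on that domain;*

*(c) $\Delta(h')\le\Delta(h)+\tau$, and $\sup_j|\partial_j(h'-h)(I)|\le\rho'$ for all $I\in\mathcal C$.*

*Proof.* We write $\|\cdot\|$ for the old norm, and $\|\cdot\|_t$ for the norms of Section 3 built on $\mathfrak f'$.

Call $j$ *active* if $a_j^2\ge\tau^{0.9}\rho$. By (5.1), active modes are near in the old frame. The active set is empty or contains $0$. Put $n(\kappa)=\sum_{j\ \rm inactive}|\kappa_j|$.

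**Step 1: change of frame.** An old series can be rewritten in the form (2.1) with $M'$ in place of $M$. The rewriting does not depend on $I^\circ$. Let $|G|^*_{\ell,k}$ be the supremum over $I^\circ\in\mathcal C$ of the new block size at $t=4$. Let $\|G\|^*$ be the $\ell^s$ norm of these numbers.

Consider an old block $(\ell,k)$. Assign to each of its $k$ slots either a specific newly near label or the status "still far". This splits the block into at most $(4L+1)^k$ pieces, each lying in one new block. Fixing or restricting labels does not increase $[\cdot]$.

By (5.1), each of these slots now has weight at most $C\sqrt{\rho'}$, instead of $\sqrt\rho$. This includes newly near labels that combine into some $w_j$, because $|w_j|\le b_j^2$ in the new frame. The weights of the old near modes do not increase, and for inactive modes they are multiplied by at most $3\tau^{0.45}$. Thus the block has $\|\cdot\|^*$-norm at most
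$$(L^{101}\tau^{1/2})^k(3\tau^{0.45})^{n(\ell)}|G|_{\ell,k}.$$
This bound uses only the values of the coefficients on the new polydiscs.

Since $n(\kappa)\le n(\ell)+k$, every old series $G''$ satisfies
$$\|G''\|^*\prec\tau^{k/2}\|G''\|\quad\text{if all its far degrees are at least }k\quad(k\le5),\tag{5.2}$$
$$\|G''\|^*\prec\tau^{2.25}\|G''\|\quad\text{if all its charges have }n(\kappa)\ge5.\tag{5.3}$$
In particular $\|P_k\|^*\prec\pi_k$ and $\|Q\|^*,\|G\|^*\prec\rho'^2$.

Decompose
$$G=N+Q^\sharp+Q_{\ge5}+Y.$$
Here $N$ is the zero-charge part of $P$. The series $Q^\sharp$ is the part of $Q$ of old far degree $4$ whose four labels remain far. The series $Q_{\ge5}$ is the part of old far degree at least $5$. We have
$$\|Q^\sharp\|_1\le\tau^2\|Q\|\le\Lambda\rho'^2,\qquad\|Q_{\ge5}\|^*\prec\tau^{1/2}\rho'^2.$$
The rest is $Y=Y_0+\dots+Y_3$, where $Y_k$ has new far degree $k$ and only nonzero charges. In an ordinary step, $Y_k$ is the nonzero-charge part of $P_k$.

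**Step 2: choice of $I^\circ$.** Put $\delta=\tau^{0.95}\rho$. Call $\kappa$ *relevant* if $\kappa\ne0$ and $n(\kappa)\le4$. Call a short block of the new frame *resonant at $I$* if one of its conserving tuples has a relevant charge with $|d_\kappa(I)|<\delta$.

Let $\kappa$ be relevant and conserving. If $\kappa$ vanishes on the active set, then $|d_\kappa|>\delta$ by Lemma 4(i). Otherwise, Lemma 3(a) gives an active $j$ with $|(A\kappa)_j|\ge c_1/\sqrt{2L}$. For this $j$ we have $|\mathcal C_j|\ge\tau^{0.9}\rho/2$. Integrating first in $I_j$, we see that $|d_\kappa|<\delta$ has probability $\prec\tau^{0.05}$ in $\mathcal C$.

By Lemma 4(ii) and (iii), the charges that can make a given short block resonant lie in a fixed set of cardinality $\prec1$. So each short block is resonant with probability $\prec\tau^{0.05}$. Consequently, for $k\le3$,
$$\mathbb E\sum_{\ell:\,(\ell,k)\ \rm resonant}(|Y|^*_{\ell,k})^s\prec\tau^{0.05}(\|Y_k\|^*)^s.$$
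By Markov's inequality, outside a set of probability at most $\tau^{0.01}$, each of these four sums is at most $\tau^{0.03}(\|Y_k\|^*)^s$. Fix $I^\circ$ outside this set. Since $s=1/100$, the resonant blocks satisfy
$$\|Y_k^{\rm res}\|_4\le\tau^3\|Y_k\|^*.\tag{5.4}$$

Let $T=\sum T_k$ consist of the monomials of $Y$ with relevant charge that lie in nonresonant short blocks. Each monomial of $Y-T$ has $n(\kappa)\ge5$, or lies in a resonant block, or has $|\ell|>L^2$. The last kind gains a factor $e^{-3L}\le\tau^3$ in passing from $t=4$ to $t=1$. So (F2), (5.3) and (5.4) give
$$\|Y-T\|_1\prec\tau^{0.25}\rho'^2,\qquad\text{and, in an ordinary step,}\quad\|Y_k-T_k\|_1\prec\tau^{2.25}\pi_k.\tag{5.5}$$

**Step 3: the zero-charge part.** In the old frame,
$$N=N_0+N_2+N_4=\phi+\sum_{j\ \rm far}\phi_jw_j+\tfrac12\sum_{i,j\ \rm far}\phi_{ij}w_iw_j,$$
where
$$|\phi|\le\pi_0,\qquad|(\phi_j)|_{(1)}\le C\pi_2/\rho,\qquad|(\phi_{ij})|_{(2)}+\sup|\phi_{jj}|\le C\pi_4/\rho^2.$$
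Replace $\phi,\phi_j,\phi_{ij}$ by their Taylor polynomials at $c'$ of degrees $2,1,0$ respectively. This gives a quadratic polynomial $\hat N$ in the actions. Put $h'=h+\hat N$.

On the new polydisc, the three Taylor remainder operators have norms $O(\tau^3)$, $O(\tau^2)$ and $O(\tau)$. By (F3) and Step 1,
$$\|N_k-\hat N_k\|_4\prec\tau^3\pi_k.\tag{5.6}$$

By Cauchy's estimates, the Hessian of $\hat N$ has entries $O(\tau^{12})$. Its far–far part has $(2)$-norm $O(\tau^{12})$, and each of its at most $2L$ near rows has $(1)$-norm $\prec\tau^{12}$. Extend the far–far decomposition to $\mathbb Z^2$, and correct the near rows and columns one at a time. This shows that the whole Hessian has $(2)$-norm $\prec\tau^{12}$.

Consider the point whose old near actions are $c'_j$ and whose old far actions vanish. There the entries of $\nabla\hat N$ are $O(\rho\tau^{16})$. This point is at $\ell^1$ distance $\prec\rho$ from every $I\in\mathcal C$, and at distance at most $2$ from the origin. This proves (c).

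**Step 4: the homological equation.** From now on, near and far refer to the new frame. Let $d_\kappa(w)$ be the divisor evaluated with the far actions set to zero. On the polydisc of radius $4\rho'$, the charges of $T$ satisfy
$$|d_\kappa(w)-d_\kappa(I^\circ)|\prec\rho'=\tau^{0.05}\delta.$$
Hence $|d_\kappa(w)|\ge|d_\kappa(I^\circ)|/2\ge\delta/2$.

Define $S=\sum S_k$ by multiplying each monomial of $T_k$ by $i/d_\kappa(w)$. The series $S$ is real, because all our selections are invariant under $\kappa\mapsto-\kappa$.

We check that $S$ is a generator. On unpaired tuples, Lemma 4(iii) gives $|d_\kappa(w)|^{-1}\prec\delta^{-1}\langle\Omega\rangle^{-1}$, which is square summable by Lemma 4(ii).

The paired part of a block is $u^{[\ell]}\sum_jg_jw_j$ or $u^{[\ell]}z_\beta\sum_jg_jw_j$, with a single label $\beta$. Here $|(g_j)|_{(1)}\le C[g]$, and there is a single divisor. Write $g_j=y_*+y_j$. The constant contributes to $\mathfrak mS^1$, and the $\ell^2$ part contributes to $S^0$. Therefore
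$$|S_k|_{\rm g}\prec\|T_k\|_4/\delta=\tau^{0.05}\|T_k\|_4/\rho',\qquad|S|_{\rm g}\prec\tau^{0.05}\rho'.\tag{5.7}$$

By Lemma 1 in the frame $t=4$, we have $|X_S|_W\le\tau^{0.04}$ and $|\{w_j,S\}|\le\tau^{0.04}\rho'$. Up to time $\tau^{-0.02}$, the flow therefore moves $z$ by at most $\tau^{0.02}$ and each $w_j$ by at most $\tau^{0.02}\rho'$. Since $|c'_j-c_j|\le\rho/8$ for the old near modes, (a) follows.

By construction,
$$\{h,S_k\}=-T_k+E_k,$$
where $E_k$ is obtained by multiplying each monomial of $S_k$ by $i\sum_{j\ \rm far}(A\kappa)_jw_j$. Equivalently, $E_k$ is the part of far degree $k+2$ of $\{Z,S_k\}$, where
$$Z=\tfrac12\sum A_{ij}(w_i-c'_i)(w_j-c'_j),\qquad c'_j:=0\text{ for far }j.$$
The matrix $A$ has bounded diagonal and bounded $(2)$-norm, so its rows have bounded $(1)$-norms. Hence $\|Z\|_4\prec\rho'^2$. Lemma 2 and (5.7) give
$$\|E_k\|_2+\|\{Q,S_k\}\|_2\prec\tau^{0.05}\|T_k\|_4,\qquad\|\{P,S\}\|_2\prec\tau^{0.05}\pi_4\|T\|_4/\rho'^2.\tag{5.8}$$

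**Step 5: the new perturbation.** By (5.8), $\{h+G,S\}$ is a series with $\|\cdot\|_2\prec\|T\|_4$. By (a), the Taylor series of $t\mapsto(h+G)\circ\Phi^t$ converges at $t=1$. This gives (b), with
$$G'=Q^\sharp+Q_{\ge5}+(N-\hat N)+(Y-T)+\sum_k\big(E_k+\{Q,S_k\}\big)+\{P,S\}+\mathcal R,$$
where $\mathcal R=\sum_{n\ge1}\operatorname{ad}_S^n\{h+G,S\}/(n+1)!$. By (3.2),
$$\|\mathcal R\|_1\prec\tau^{0.05}\|T\|_4^2/\rho'^2.$$

Since $\|T\|_4\prec\rho'^2$, our estimates give $\|G'-Q^\sharp\|_1\prec\tau^{0.05}\rho'^2$. Thus
$$\|G'-Q^\sharp\|_1\le\tau^{0.04}\rho'^2.$$
The series $Q^\sharp$ contributes only to $Q'$. Hence $\|Q'\|_1\le2^{1/s}\Lambda\rho'^2$ and $\|P'_k\|_1\le\tau^{0.04}\rho'^2$. In an enlarging step $\tau^{0.04}=\tau'^{20}$, so that case is complete.

In an ordinary step we have $\|T_k\|_4\prec\pi_k$, and we bound $P'$ term by term.

- $Q^\sharp$ and $Q_{\ge5}$ do not contribute to $P'$.
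- $N-\hat N$ and $Y-T$ contribute $\prec\tau^{2.25}\pi_k$ to $P'_k$, by (5.5) and (5.6).
- $E_k+\{Q,S_k\}$ has far degree at least $k+2$ and norm $\prec\pi_k$. So it contributes $\prec\tau^4\pi_{k'}$ to each $P'_{k'}$.
- $\{P,S\}$ and $\mathcal R$ have norm $\prec\pi_3\pi_4/\rho'^2=\tau^4\pi_0$.

Therefore $\|P'_k\|_1\le\tau^{2.2}\pi_k\le\rho'^2\tau'^{20-2k}$. ∎

## 6. The initial state

Put $\tau_0=(32\varepsilon)^{1/11}$, $\rho_0=\tau_0^{21}$, $\sigma_0=3-3\tau_0^\gamma$ and $R_0=1.9$.

Given $\rho>0$, bisect each interval $[\eta a_j^2,a_j^2]$ repeatedly until the pieces have length at most $\rho/8$. This partitions $\mathcal I$ into finitely many *$\rho$-cells*, whose sides satisfy the length conditions of Proposition 5. The partitions become finer as $\rho$ decreases.

For each $\rho_0$-cell we construct a state $h_0+G_0=H\circ\Psi_0$ with parameters $(\mathfrak f_0,\tau_0,\Lambda_0)$, where $\Lambda_0\geq1$ depends only on $f$. It will satisfy $\Delta(h_0)\le\tau_0$, and $|\Psi_0-\mathrm{id}|_W\le\tau_0$ on $\mathcal D(\mathfrak f_0,R_0)$.

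**Case (A).** Take $M_0=0$ and $\Psi_0=\mathrm{id}$. The array of $F_n\int|u|^{2n}\frac{dx}{2\pi}$ equals the constant $F_n(n!)^2$ on conserving tuples. So this block has size at most $|F_n|\rho_0^n$.

The zero-charge quartic part is $F_2\big(2(\sum w_j)^2-\sum w_j^2\big)$. Add it to $\sum\lambda_jw_j$ to form $h_0$. Then $\mu=2F_2$, $\Delta(h_0)=0$, $P=0$ and $\|Q\|\le\Lambda_0\rho_0^2$.

**Case (B).** Take $M_0=1$, and choose $c_0\in[1/2,1]$ in the zeroth side of the cell. The rescaled $F$ equals $F_qy^q+O(r^2)$ on any fixed disc. Let $u'=\sum_{j\ne0}u_je^{ijx}$ and $v'=\sum_{j\ne0}v_je^{-ijx}$. The nonlinear part of $H$ is
$$\sum_{k_1,k_2}\frac{\partial_{u_0}^{k_1}\partial_{v_0}^{k_2}F(u_0v_0)}{k_1!\,k_2!}\int u'^{k_1}v'^{k_2}\frac{dx}{2\pi}.$$
Each term is a block whose array is constant on conserving tuples. By Cauchy's estimate, its size at $t=4$ is at most $C(C\rho_0)^{(k_1+k_2)/2}$. So the part of far degree at least $4$ has norm at most $C\rho_0^2$.

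The zero-charge part of far degree at most $4$ is
$$N=F(w_0)+F^{[1]}(w_0)\,\mathfrak m+\tfrac14F^{[2]}(w_0)\Big(2\mathfrak m^2-\sum_{j\ne0}w_j^2\Big),$$
where $F^{[k]}(u_0v_0)=(\partial_{u_0}\partial_{v_0})^kF(u_0v_0)$. Let $\hat N$ be its quadratic Taylor polynomial at $(c_0,0)$, and put $h_0=K\sum\lambda_jw_j+\hat N$. Then $\|N-\hat N\|_4\le C\rho_0^3$.

For $F=y^q$ we have $F^{[1]}=q^2y^{q-1}$ and $F^{[2]}=q^2(q-1)^2y^{q-2}$. Hence $h_0$ has the form (4.1), with $\mu=\frac12F_qq^2(q-1)^2c_0^{q-2}$ and $\Delta(h_0)=O(r^2)$.

Let $T$ be the nonzero-charge part of far degree at most $3$. It has no paired tuples. Each of its charges either has $|\kappa|=4$, or equals $\pm(\mathbf e_{j_1}+\mathbf e_{j_2}+\mathbf e_{j_3}-3\mathbf e_0)$ with $j_1^2+j_2^2+j_3^2\ge6$. By Lemma 4(i) and $|\kappa\cdot\lambda-\Omega|\le3$, we get $|\kappa\cdot\lambda|\ge\langle\Omega\rangle/C$.

Multiply each monomial of $T$ by $i/(K\kappa\cdot\lambda)$. By Lemma 4(ii), this gives a real generator $S$ with $\{K\sum\lambda_jw_j,S\}=-T$ and $|S|_{\rm g}=O_\varepsilon(1/K)$. Let $\Psi_0$ be its time-one map.

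Lemmas 1 and 2 give $\Psi_0-\mathrm{id}=O_\varepsilon(1/K)$ and $H\circ\Psi_0=H-T+O_\varepsilon(1/K)$ in $\|\cdot\|_1$. Thus
$$\|P_k\|\le C\rho_0^3+O_\varepsilon(1/K)\le\rho_0^2\tau_0^{20}$$
for $r\le r_*$, and we have the required state.

## 7. Proof of the theorem

### The parameters

We run cycles, each consisting of one enlarging step followed by $700$ ordinary steps. At the start of cycle $i\ge0$, the small parameter is $t_i=\tau_0^{\chi^i}$, where $\chi=1.01^{700}/500\in(2,3)$. The enlarging step of this cycle sets $M'=\lfloor t_i^{-\gamma/500}\rfloor$.

Index all steps by $n\ge0$. During cycle $i$ we have $t_i^3\le\tau_n\le t_i^{1/500}$. So $M_n\le M_{n+1}\le L_n$, and $\Lambda_n=2^{n/s}\Lambda_0\le L_n$. For each fixed $b>0$ and small $\varepsilon$,
$$\sum_n\tau_n^b\le\varepsilon^{b/6000}.\tag{7.1}$$
Consequently $\sigma_n\ge2$, $\Delta(h_n)\le\Delta_0$, and $R_{n+1}:=R_n-\tau_n^{0.02}\ge3/2$.

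It remains to check (5.1). For $n=0$, its left side is at most $4\varepsilon=\sqrt{\rho_1}/8$. For a step $n\ge1$ in cycle $i$,
$$M_n\ge t_i^{-\gamma/2000},\qquad\rho_{n+1}\ge\tau_0^{21}\prod_{i'\le i}t_{i'}^{3\cdot701}\ge t_i^{5000}.$$
Since $\sum_{|j|\ge M}a_j\le4\varepsilon M^{1-p}$ for $M\geq1$, condition (5.1) holds whenever
$$p\ge p_0:=1+5\cdot10^6/\gamma.$$

### The set of actions

All $\rho_0$-cells *survive*. Given a surviving $\rho_n$-cell with its state, apply Proposition 5. A $\rho_{n+1}$-subcell survives if it contains a nonexceptional point $I^\circ$. We choose one such point and attach the resulting state to the subcell.

The discarded subcells consist of exceptional points, so they have relative measure at most $\tau_n^{0.01}$. By (7.1), the Borel set $\mathcal G$ of points all of whose cells survive has measure at least $1-\varepsilon^\nu$.

Each $I\in\mathcal G$ determines states $H_n=h_n+G_n$, domains $\mathcal D_n=\mathcal D(\mathfrak f_n,R_n)$, flows $\Phi_n^t$, and maps $\Psi_{n+1}=\Psi_n\circ\Phi_n^1$. On $\mathcal D_n$ we have $H\circ\Psi_n=H_n$ and $|\Psi_n|_W<2$.

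### The frequencies

By Proposition 5(c), the vectors $\omega^n=\nabla h_n(I)$ converge to a limit $\omega$, with $\|\omega-\omega^n\|_\infty\le2\tau_n\rho_n$.

Fix a finitely supported integer vector $\kappa\ne0$, and a set $J$ as in Lemma 3(b). For large $n$, all sides of the $\rho_n$-cells indexed by $J$ have length at least $\rho_n/16$. On each surviving cell, $\kappa\cdot\omega^n$ is affine, with slope at least $c_1/\sqrt{|J|}$ in one of these directions.

If $\kappa\cdot\omega=0$, then $|\kappa\cdot\omega^n|\le2|\kappa|\tau_n\rho_n$. This event has measure $O_\kappa(\tau_n)$, which tends to $0$. So after removing a null set from $\mathcal G$, the $\omega_j$ are rationally independent.

The frequencies in the original time variable are $\omega/K$. Assertion 3 now follows from (4.2) and (7.1).

### The torus

Let $z_I(\theta)_{j^\pm}=\sqrt{I_j}e^{\pm i\theta_j}$. If $\sup|\operatorname{Im}\theta_j|<1/4$, the point $z=z_I(\theta)$ lies in every $\mathcal D_n$.

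The map $t\mapsto\Psi_n(\Phi_n^tz)$ is holomorphic and bounded by $2$ for $|t|<\tau_n^{-0.02}$. The Schwarz lemma gives
$$|\Psi_{n+1}(z)-\Psi_n(z)|_W\le4\tau_n^{0.02}.$$
So $\Psi_n\circ z_I$ converges uniformly on the strip to a holomorphic map $\mathcal U$ with $|\mathcal U-z_I|_W\le\varepsilon^\nu$. For real $\theta$ it has the form $\mathcal U=(U,\bar U)$.

By Cauchy's estimate, $\mathcal U-z_I$ is $4\varepsilon^\nu$-Lipschitz on $\mathbb T^{\mathbb Z}$ for the sup distance. If $\eta=1/2$, then $z_I$ is bi-Lipschitz with absolute constants, so $U$ is injective.

### Invariance

A generator has finitely many blocks, each with a bounded array. By (F1), its vector field is therefore also holomorphic from an open subset of $\ell^1$ to $\ell^1$. Hence $\Psi_n$ extends holomorphically to an $\ell^1$-neighbourhood of each point of $\mathcal D_n$. It preserves the form
$$\varpi(y,y')=i\sum_j(y_{j^+}y'_{j^-}-y_{j^-}y'_{j^+}),$$
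and its differential maps $W$ onto $W$.

Since $\sum j^2a_j<\infty$, the fields $X_H$ and $X_{H_n}$ take values in $\ell^1$. For $y\in W$ we have $dH(y)=\varpi(X_H,y)$, and likewise for $H_n$. Differentiating $H\circ\Psi_n=H_n$ in the directions of $W$ therefore gives
$$X_H\circ\Psi_n=d\Psi_n\,X_{H_n}.$$

Let $z=z_I(\theta)$ with $\theta$ real, and put $X=X_{G_n}(z)$. Lemma 1 gives $|X|_W\le C\Lambda_n\rho_n$ and $|dw_j(X)|\le C\Lambda_n\rho_n^2$. The numbers $\Lambda_n$ grow exponentially, while $\rho_n$ decays doubly exponentially. So for large $n$ and complex $|t|\le\rho_n^{-1/3}$, we have $|z+tX|_W<3/2$ and
$$|w_j(z+tX)-I_j|\le C\Lambda_n^2\rho_n^{4/3}<\rho_n/8.$$
Thus $z+tX\in\mathcal D_n$, and Cauchy's estimate gives $|d\Psi_n(z)X|_W\le2\rho_n^{1/3}$.

The curve $t\mapsto z_I(\theta-\omega^nt)$ is $C^1$ in $\ell^1$ and is an orbit of $X_{h_n}$. Its image $y_n(t)$ under $\Psi_n$ consequently satisfies
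$$|\dot y_n-X_H(y_n)|_W\le2\rho_n^{1/3}.$$
Also $y_n(t)\to\mathcal U(\theta-\omega t)$ in $W$, locally uniformly in $t$. Passing to the limit in the integrated equations, component by component, shows that the limit solves Hamilton's equations. It is a classical solution because $\sum j^2a_j<\infty$. Undoing the normalisation of Section 2 gives assertion 1.

Each $\Psi_n\circ z_I$ is continuous from the product topology to $\ell^1$, and hence so is $U$. The bound $|U_j|\le2a_j$ upgrades this to continuity in $H^m$ for $m<p-\frac12$. This completes assertion 2.

Finally, let $\eta=1/2$. Assertion 2 gives $\frac12\sqrt{I_j}\le|U_j|\le2\sqrt{I_j}$, so the torus is maximal and does not meet $H^{p-1/2}$. Its orbits are dense by Kronecker's theorem. This proves assertion 4. ∎
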